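# Capacity determines Zolotarev numbers and Chebyshev norms up to a constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zolotarev numbers $Z_n(E,G)$ control the singular values of matrices with displacement structure and the convergence of the ADI method. We prove that $h^{-n}\le Z_n(E,G)\le e^{10}h^{-n}$ for every $n$ and every pair of disjoint continua, where $\log h=1/\operatorname{cap}(E,G)$. No regularity or quantitative separation is assumed. The same method shows that the Chebyshev polynomials of every continuum $K$ have norm at most $55\operatorname{cap}(K)^n$, which answers a question of Pommerenke. Both results extend, with constants depending on the sets, to all Parreau–Widom sets in the plane, and so to all finite unions of continua. As a consequence we find the exact worst-case order of singular value decay for normal Sylvester equations with a rank-one right-hand side and spectra in any two disjoint continua.

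## 1. Introduction

### 1.1 The problem

Let $A$ and $B$ be normal matrices with spectra in disjoint compact sets $E$ and $G$, and let
$$AX-XB=F.$$
If $r$ is a rational function of degree at most $n$ with no poles on $E$ and no zeros on $G$, then $X-r(A)Xr(B)^{-1}$ has rank at most $n\operatorname{rank}F$. This matrix is the ADI iterate whose shifts are the zeros and poles of $r$ [3, 15]. The singular values of $X$ and the ADI error are therefore governed by the Zolotarev numbers
$$Z_n(E,G)=\inf_{\deg r\le n}\frac{\sup_E|r|}{\inf_G|r|}.$$

Townsend and Wilber [15] extended this approach to right-hand sides of high rank. Their explicit bounds concern two disks or two intervals, for which $Z_n$ is known. For general sets, Gonchar [8] proved
$$Z_n(E,G)\ge h^{-n},\qquad Z_n(E,G)^{1/n}\to h^{-1},\qquad h=\exp\frac1{\operatorname{cap}(E,G)},\tag{1}$$
where $\operatorname{cap}(E,G)$ is the condenser capacity. An $n$th-root limit gives no bound for any particular $n$. The basic question, taken up in [12], is whether $Z_n\le Ch^{-n}$.

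The polynomial version of this question is classical. For a compact set $K\subset\mathbb C$ of positive capacity, the *Widom factors* are
$$W_n(K)=\operatorname{cap}(K)^{-n}\min\{\|P\|_K:\ P\text{ monic of degree }n\},$$
where $\|\cdot\|_K$ is the supremum norm. They satisfy $W_n\ge1$. Pommerenke asked, by 1972, whether they can be unbounded for a continuum; see [1]. Christiansen, Simon and Zinchenko [6, §3] pose the same problem for sets with finitely many components. It is still listed as open in [7].

Throughout, a *continuum* is a compact connected set with more than one point. For a compact set $K$ with connected complement, write $\Omega_K=\widehat{\mathbb C}\setminus K$. Let $g_K(z,t)$ be the Green function of $\Omega_K$, and put $g_K=g_K(\cdot,\infty)$, extended by zero on $K$. We call $K$ a *Parreau–Widom set* if it has positive capacity, $g_K$ is continuous, and
$$PW(K)=\sum_{\nabla g_K(c)=0}g_K(c)<\infty .$$
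The sum is over critical points in $\mathbb C\setminus K$, always counted with multiplicity. Finite unions of continua with connected complement are Parreau–Widom sets, and so are many Cantor sets.

### 1.2 The best previous results

For Zolotarev numbers:

- For two disks, $Z_n=h^{-n}$ (Starke [14]). For two real intervals, $Z_n\le4h^{-n}$ (from Zolotarev's solution; see [3]).
- For two general Jordan regions, the best explicit bound I know is Ganelius's $Z_n\le4000n^2h^{-n}$, as quoted in [12].
- For Jordan regions of finite total boundary rotation, Rubin, Townsend and Wilber [12] built on Ganelius's construction to prove
$$\limsup h^nZ_n\le(2\operatorname{Rot}E+1)(2\operatorname{Rot}G+1).$$
They also gave an explicit bound for $n$ above a threshold.

For Widom factors:

- They are bounded for finite unions of smooth curves and arcs (Widom [16]), and of quasiconformal curves and arcs (Andrievskii [1]; see also [2]).
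- For an arbitrary continuum, or a finite union of continua, $W_n=O(\log n)$ (Andrievskii [1]).
- For Parreau–Widom subsets of the real line, $W_n\le2e^{PW(K)}$ (Christiansen, Simon and Zinchenko [5]).

### 1.3 New results

**Theorem 1.** *For all disjoint continua $E,G\subset\widehat{\mathbb C}$ and all $n\ge0$,*
$$h^{-n}\le Z_n(E,G)\le e^{10}h^{-n}.$$

**Theorem 2.**

(a) *For every continuum $K\subset\mathbb C$ and every $n\ge1$, $W_n(K)\le55$.*

(b) *For every Parreau–Widom set $K\subset\mathbb C$,*
$$\sup_nW_n(K)\le62\,e^{20\,PW(K)},\qquad \limsup_{n\to\infty}W_n(K)\le55\,e^{PW(K)}.$$

**Theorem 3.** *If $E,G\subset\mathbb C$ are disjoint Parreau–Widom sets, then $Z_n(E,G)\le C(E,G)\,h^{-n}$ for all $n$.*

Theorem 2 settles both problems on Widom factors above. Filling holes does not change $W_n$, and finitely many isolated points can be handled by a fixed polynomial factor. Andrievskii [1] records a remark of Pommerenke attributing an unbounded example to Wrase, and notes that he could find no proof. By Theorem 2(a), no such continuum exists.

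Some hypothesis is needed in (b), since certain Julia sets have unbounded Widom factors. The factor $e^{PW(K)}$ is optimal, since the upper limit equals $2e^{PW(K)}$ for generic finite unions of real intervals. See [6, §2] for both facts.

For matrices, with $\|\cdot\|$ the spectral norm, we obtain the following.

**Theorem 4.** *Let $E,G\subset\mathbb C$ be disjoint continua. Let $A,B$ be normal with spectra in $E,G$, and let $AX-XB=F$.*

(a) *If $\operatorname{rank}F=\rho$, then $\sigma_{k\rho+1}(X)\le e^{10}h^{-k}\|X\|$. The least number of ADI steps that guarantees relative error $\varepsilon\in(0,1)$ for all such equations, with shifts depending only on $E,G,\varepsilon$, lies between*
$$\operatorname{cap}(E,G)\log\tfrac1\varepsilon\qquad\text{and}\qquad\left\lceil\operatorname{cap}(E,G)\left(\log\tfrac1\varepsilon+10\right)\right\rceil .$$

(b) *For $F$ of any rank and any integers $s_1,\dots,s_k\ge0$ with sum $t$,*
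$$\sigma_{t+1}(X)\le\frac{3}{\operatorname{dist}(E,G)}\Big(\sigma_{k+1}(F)+e^{10}\sum_{i=1}^kh^{-s_i}\sigma_i(F)\Big).$$

(c) *There is $c=c(E,G)>0$ such that, for every $k$, some such equation with $\operatorname{rank}F=1$ has $\sigma_{k+1}(X)\ge c\,h^{-k}\|X\|$.*

With $s_i=k+1-i$, part (b) extends the main bounds of [15], up to constants, from disks and intervals to arbitrary continua. The numerical constants are not claimed to be sharp. For convex sets and large $n$, the constant in [12] is smaller.

**Method.** The upper bounds in [1, 12] start from Faber polynomials or Faber rational functions. Normalized Faber polynomials of a rough set can grow like a power of $n$. We instead estimate the measures that solve the dual problem. Their Cauchy transforms decay exponentially across level curves. A conformally invariant inequality, Lemma 5, says that a large Cauchy transform cannot decay that fast, so the transforms are bounded. For disconnected sets, a variational argument first enlarges the set to control the critical points of its Green function.

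Standard facts on univalent functions and potential theory are taken from [10, 11, 13]. We write $\mathcal P_n$ for the polynomials of degree at most $n$.

## 2. A collar inequality

For a complex measure $\mu$ with compact support in $\mathbb C$, let $\|\mu\|$ be its total variation and put
$$\widehat\mu(\zeta)=\int\frac{d\mu(z)}{\zeta-z}.$$
A *form* is a holomorphic differential $\omega=k(\zeta)\,d\zeta$. It is holomorphic at $\infty$ when $k=O(\zeta^{-2})$.

Let $\mu$ be supported on a compact set $K\subset\mathbb C$. A form defined near $K$, off $K$, has *source $\mu$ on $K$* if $\omega-\widehat\mu\,d\zeta$ extends holomorphically across $K$. If $\phi$ is holomorphic near $K$, then $\phi\omega$ has source $\phi\mu$, because
$$\phi(\zeta)\widehat\mu(\zeta)-\widehat{\phi\mu}(\zeta)=\int\frac{\phi(\zeta)-\phi(z)}{\zeta-z}\,d\mu(z).$$

Let $K\subset\mathbb C$ be a continuum with connected complement. A *collar* of $K$ is a conformal map $\Psi$ from $\{1<|w|<e^m\}$ onto $U\setminus K$. Here $0<m\le\infty$, the set $U\supset K$ is a simply connected domain in $\widehat{\mathbb C}$, and the unit circle corresponds to $K$. For $0<s<m$, let $\Gamma_s=\Psi(\{|w|=e^s\})$, and let $U_s$ be the Jordan domain bounded by $\Gamma_s$ that contains $K$. Put
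$$\|\omega\|_s=\frac1{2\pi}\int_{\Gamma_s}|\omega|,\qquad\kappa(x)=\frac{\pi(1-x)}{\sin\pi x}\quad(0<x<1).$$
The function $\kappa$ is decreasing, and
$$\kappa(1/5)<4.28,\qquad\kappa(1/8)<7.19,\qquad\kappa(2/9)<3.81 .$$

**Lemma 5.** *Let $\omega$ be a form on $U\setminus K$ with source $\mu$ on $K$. For $0<a<b<m$,*
$$\|\omega\|_a\le\kappa(a/b)\,\big(e\,\|\omega\|_b+(1+e)\|\mu\|\big).$$

*Proof.* Write $\kappa=\kappa(a/b)$. For $z\in K$, let $\varphi_z$ map $U_b$ conformally onto the unit disk $\mathbb D$, with $\varphi_z(z)=0$. It extends analytically across $\Gamma_b$.

**Step 1: a distortion estimate.** The map $\tau=\varphi_z\circ\Psi$ sends $\{1<|w|<e^b\}$ univalently into $\mathbb D\setminus\{0\}$. It sends the outer circle onto the unit circle with degree one. By reflection it extends to a univalent map of $\{1<|w|<e^{2b}\}$ into $\mathbb C\setminus\{0\}$.

On the strip $0<\operatorname{Re}t<2b$, define $f(t)=\log\tau(e^t)$. Then
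$$f(t+2\pi i)=f(t)+2\pi i,\qquad f(2b-\bar t)=-\overline{f(t)}.$$
The first identity and the univalence of $\tau$ show that $f$ is univalent.

Every univalent function $H$ on $\mathbb D$ satisfies
$$\frac{|H'(0)H'(x)|}{|H(x)-H(0)|^2}\le\frac1{|x|^2(1-|x|^2)}.\tag{2}$$
Indeed, $S(\zeta)=H'(0)/(H(1/\zeta)-H(0))=\zeta+O(1)$ is univalent in $|\zeta|>1$. The area theorem gives $|S'(\zeta)|\le(1-|\zeta|^{-2})^{-1}$, which is (2).

Let $\operatorname{Re}t=a$, $t^*=2b-\bar t$ and $\alpha=\pi a/(2b)$. The strip has conformal radius $(4b/\pi)\sin\alpha$ at both $t$ and $t^*$. The pseudohyperbolic distance between these points is $\cos\alpha$. Also $|f'(t^*)|=|f'(t)|$ and $|f(t)-f(t^*)|=2|\operatorname{Re}f(t)|$. Transferring (2) to the strip gives
$$|f'(t)|\le\frac{2|\operatorname{Re}f(t)|}{(4b/\pi)\sin\alpha\cos\alpha}=\frac{\kappa}{b-a}\,|\operatorname{Re}f(t)|\qquad(\operatorname{Re}t=a).\tag{3}$$

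**Step 2: a point source.** Let $\omega_z=d\varphi_z/\varphi_z$. In the coordinate $t$, this form is $f'(t)\,dt$. Since $f(t)-t$ is periodic and holomorphic, its mean over a vertical period does not depend on $\operatorname{Re}t$. Hence the negative function $\operatorname{Re}f$ has mean $a-b$ on $\operatorname{Re}t=a$. Integrating (3), we obtain
$$\|\omega_z\|_a\le\kappa,\qquad\text{while}\qquad\|\omega_z\|_b=1.\tag{4}$$

**Step 3: no source.** We claim that a form $\omega_0$ holomorphic near $\overline{U_b}$ satisfies
$$\|\omega_0\|_a\le e\kappa\,\|\omega_0\|_b.\tag{5}$$
We use the device from Uchiyama's proof of the Carleson embedding theorem (see [9]).

Fix $z\in K$ and write $\omega_0=k(\xi)\,d\xi$ in the coordinate $\xi=\varphi_z$. Put $s(\xi)=\log|\tau^{-1}(\xi)|$ and
$$p=\frac{\max(s-a,0)}{b-a},$$
with $p=0$ on $\varphi_z(K)$. The function $p$ is continuous and subharmonic near $\overline{\mathbb D}$, and equals $1$ on the unit circle. Its Laplacian is the measure $(b-a)^{-1}|\nabla s|\,|d\xi|$ on the curve $\gamma=\varphi_z(\Gamma_a)$.

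The function $v=|k|e^p$ satisfies $\Delta v\ge v\,\Delta p$ as measures. To see this, apply $\Delta e^u\ge e^u\Delta u$ to $u=\frac12\log(|k|^2+\epsilon)+p_\epsilon$, where $p_\epsilon$ is a mollification of $p$, and let $\epsilon\to0$. Since $v(0)\ge0$, the Poisson–Jensen formula gives
$$e\int_{|\xi|=1}|k|\,|d\xi|\ \ge\ \int_{\mathbb D}\log\frac1{|\xi|}\,d(\Delta v)\ \ge\ \int_\gamma|k|\,\frac{|\nabla s|\log(1/|\xi|)}{b-a}\,|d\xi|.$$
On $\gamma$ we have $\xi=e^{f(t)}$ with $\operatorname{Re}t=a$. Thus $\log(1/|\xi|)=|\operatorname{Re}f(t)|$ and $|\nabla s|=1/|\xi f'(t)|\ge1/|f'(t)|$. By (3), the fraction in the last integral is at least $1/\kappa$. This proves (5).

**Step 4: the general case.** For a fixed conformal map $\varphi:U_b\to\mathbb D$,
$$\omega_z=d\log\frac{\varphi-\varphi(z)}{1-\overline{\varphi(z)}\,\varphi}.$$
So $\omega_z$ depends continuously on $z\in K$. It is holomorphic on a fixed neighborhood of $\overline{U_b}$, except for a simple pole at $z$ with residue $1$. Therefore $\int\omega_z\,d\mu(z)$ has source $\mu$, and
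$$\omega_0=\omega-\int\omega_z\,d\mu(z)$$
extends holomorphically across $K$. By (4) and (5),
$$\|\omega\|_a\le\|\omega_0\|_a+\kappa\|\mu\|\le e\kappa\big(\|\omega\|_b+\|\mu\|\big)+\kappa\|\mu\|.\qquad\blacksquare$$

## 3. Connected sets

### 3.1 Proof of Theorem 2(a)

We may assume that $K$ has connected complement. Let $t_n$ be the distance in $C(K)$ from $z^n$ to $\mathcal P_{n-1}$. By the Hahn–Banach theorem, there is a measure $\mu$ on $K$ that annihilates $\mathcal P_{n-1}$ and satisfies $\|\mu\|=1$ and $\int z^n\,d\mu=t_n$. Thus
$$\widehat\mu(\zeta)=t_n\zeta^{-n-1}+O(\zeta^{-n-2}).$$

Use the exterior Riemann map $\Psi(w)=\operatorname{cap}(K)w+O(1)$ as the collar, and let $\omega=\widehat\mu\,d\zeta$. The function
$$w^{n+1}\,\widehat\mu(\Psi(w))\,\Psi'(w)$$
is holomorphic for $1<|w|\le\infty$ and equals $W_n(K)$ at infinity. The mean of its modulus on $|w|=e^s$ is $e^{ns}\|\omega\|_s$. This quantity is therefore nonincreasing in $s$ and at least $W_n(K)$.

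Take $a=1/n$ and $b=5/n$. Then $\|\omega\|_b\le e^{-4}\|\omega\|_a$, and Lemma 5 gives
$$\|\omega\|_a\le4.28\,\big(e^{-3}\|\omega\|_a+1+e\big).$$
Hence
$$W_n(K)\le e\,\|\omega\|_a\le\frac{4.28\,e(1+e)}{1-4.28\,e^{-3}}<55.\qquad\blacksquare$$

### 3.2 Proof of Theorem 1

The lower bound is (1). Since $Z_n\le1$, we may assume $h^n\ge e^{10}$.

Exactly one component $D$ of $\widehat{\mathbb C}\setminus(E\cup G)$ is a ring domain separating $E$ from $G$. Replace $E$ and $G$ by the two components of $\widehat{\mathbb C}\setminus D$. This leaves $h$ unchanged and does not decrease $Z_n$. After a Möbius transformation, $\infty\in D$. Let
$$\Phi:D\to\{1<|w|<h\}$$
be conformal, with the unit circle corresponding to $E$.

Choose $z_E\in E$ and $z_G\in G$. The function $\Phi(z)(z-z_G)/(z-z_E)$ has no zeros in $D$ and has winding number zero around the ring. By Cauchy's formula, its logarithm can be written as $\ell_E-\ell_G$, with $\ell_E$ holomorphic on $\Omega_E$ and $\ell_G$ holomorphic on $\Omega_G$. Thus
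$$\Phi=\Phi_E/\Phi_G,\qquad\Phi_E=(z-z_E)e^{\ell_E},\qquad\Phi_G=(z-z_G)e^{\ell_G}.$$
The function $\Phi_E$ is holomorphic and zero-free on $\mathbb C\setminus E$, with a simple pole at infinity. The same holds for $\Phi_G$ on $\mathbb C\setminus G$.

**Claim.** There is $P\in\mathcal P_n$ with
$$\big|P/\Phi_G^n\big|\le90\ \text{ on }E,\qquad\big|P/\Phi_E^n-1\big|\le\tfrac13\ \text{ on }G.\tag{6}$$

Give $C(E)\oplus C(G)$ the norm $\max(\|u\|_E/90,\ 3\|v\|_G)$. The claim says that $(0,1)$ lies within distance $1$ of the finite-dimensional subspace $\{(P\Phi_G^{-n},P\Phi_E^{-n}):P\in\mathcal P_n\}$. By Hahn–Banach, it suffices to prove
$$|\nu(G)|\le90\|\mu\|+\tfrac13\|\nu\|\tag{7}$$
whenever $\mu$ and $\nu$ are measures on $E$ and $G$ such that
$$\lambda=\Phi_G^{-n}\mu+\Phi_E^{-n}\nu$$
annihilates $\mathcal P_n$.

For such measures, $\widehat\lambda=O(\zeta^{-n-2})$. So the forms
$$\omega=\Phi_G^n\,\widehat\lambda\,d\zeta,\qquad\eta=\Phi_E^n\,\widehat\lambda\,d\zeta=\Phi^n\omega$$
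are holomorphic on all of $D$, including infinity. The form $\omega$ has source $\mu$ on $E$, and $\eta$ has source $\nu$ on $G$.

Let $\|\cdot\|_s$ refer to the curve $|\Phi|=e^s$, so that $\|\eta\|_s=e^{ns}\|\omega\|_s$. Put $a=1/n$, $b=8/n$ and $m=\log h\ge10/n$. Lemma 5 for $\omega$, in the collar $\Phi^{-1}$ of $E$, gives
$$\|\eta\|_a\le7.19\big(e^{-6}\|\eta\|_b+e(1+e)\|\mu\|\big)\le0.018\,\|\eta\|_b+73\,\|\mu\|.$$

Next use the collar $w\mapsto\Phi^{-1}(h/w)$ of $G$. There the same two curves have levels $m-b<m-a$, and $(m-b)/(m-a)\ge2/9$. Lemma 5 for $\eta$ gives
$$\|\eta\|_b\le3.81\big(e\|\eta\|_a+(1+e)\|\nu\|\big)\le10.4\,\|\eta\|_a+14.2\,\|\nu\|.$$
Combining the two inequalities,
$$0.8128\,\|\eta\|_a\le73\|\mu\|+0.2556\|\nu\|,\qquad\text{so}\qquad\|\eta\|_a\le90\|\mu\|+\tfrac13\|\nu\|.$$
The integral of $\eta$ around any level curve is $\pm2\pi i\,\nu(G)$. Hence $|\nu(G)|\le\|\eta\|_a$, which proves (7) and the claim.

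Now interchange $E$ and $G$, using the factorization $h/\Phi=(h\Phi_G)/\Phi_E$. We obtain $\widetilde P\in\mathcal P_n$ with
$$\big|\widetilde P/\Phi_E^n\big|\le90\ \text{ on }G,\qquad\big|\widetilde P/(h\Phi_G)^n-1\big|\le\tfrac13\ \text{ on }E.\tag{8}$$
The function $r=P/\widetilde P$ satisfies $|r|\le135\,h^{-n}$ on $E$ and $|r|\ge1/135$ on $G$. Therefore $Z_n\le135^2h^{-n}<e^{10}h^{-n}$. $\blacksquare$

*Remark.* Conditions (6) and (8) are convex in the polynomial coefficients. Once $\Phi$ is known, two convex problems thus produce ADI shifts whose worst-case error is within an absolute factor of the optimum.

## 4. Disconnected sets

A *finite system* is a compact set $L\subset\mathbb C$ with connected complement that is a union of finitely many disjoint continua. We use two classical facts. If $L$ has $N$ components, then $g_L$ has $N-1$ critical points. Also, $\Omega_L$ is conformally equivalent, by a map fixing $\infty$, to a domain bounded by analytic Jordan curves.

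As in Widom's work [16], the critical points enter through
$$\psi_L(z)=\sum_{\nabla g_L(c)=0}g_L(z,c),\qquad\psi_L(\infty)=PW(L).$$

For a continuum $C$ with connected complement, we have $\operatorname{diam}C\le4\operatorname{cap}C$. Löwner's inequality states that $\operatorname{dist}(z,C)\ge\operatorname{cap}(C)\,(2\cosh g_C(z)-2)$. Consequently, for every component $C$ of a finite system $L$,
$$g_L(z)\le g_C(z)\le2\sqrt{\operatorname{dist}(z,C)/\operatorname{diam}C}.\tag{9}$$

### 4.1 Enlarging the set

**Lemma 6.** *Let $K$ be a Parreau–Widom set and let $\theta,\delta>0$. There is a finite system $L\supset K$, each of whose components meets $K$, such that*
$$\theta\log\frac{\operatorname{cap}L}{\operatorname{cap}K}+PW(L)\le PW(K)+\theta\delta\tag{10}$$
*and*
$$e^{-2\psi_L}\ge1-2\theta g_L\quad\text{on }\mathbb C\setminus L.\tag{11}$$

*Proof.* **Step 1: a minimization problem.** Let $K_\delta=\{g_K\le\delta\}$. By the minimum principle, $K_\delta$ is the closure of $\{g_K<\delta\}$, and each component of this open set meets $K$. Since $K$ is compact, there are finitely many such components. The complement of $K_\delta$ is connected by the maximum principle. So $K_\delta$ is a finite system, with Green function $g_K-\delta$ on its complement. In particular, $\operatorname{cap}K_\delta=e^\delta\operatorname{cap}K$ and $PW(K_\delta)\le PW(K)$.

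Let $\mathcal A$ be the class of finite systems $L\supset K_\delta$ in which every component contains a component of $K_\delta$. We minimize
$$\mathcal J(L)=\theta\log\operatorname{cap}L+PW(L)$$
over $\mathcal A$.

Along a minimizing sequence $L_j$, the capacities are bounded. Hence the components have bounded diameters, and the sets lie in a fixed disk. Pass to a subsequence such that, for each component of $K_\delta$, the component of $L_j$ containing it converges in the Hausdorff metric. Let $L$ be the union of the limits, with its holes filled. Then $L\in\mathcal A$.

The diameters of the components are also bounded below. By (9) and the interior gradient estimate for harmonic functions, the functions $g_{L_j}$ are locally bounded and equicontinuous on $\mathbb C$. Any limit vanishes on the Hausdorff limit of $L_j$, is harmonic elsewhere, and equals $\log|z|+O(1)$ at infinity. So $g_{L_j}\to g_L$ locally uniformly, and $\operatorname{cap}L_j\to\operatorname{cap}L$. Hurwitz's theorem, applied to $\partial g_{L_j}$, gives $PW(L)\le\liminf PW(L_j)$.

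Thus $L$ is a minimizer. Comparing it with $K_\delta$ gives (10). Write $g=g_L$ and $\psi=\psi_L$.

**Step 2: the first variation.** We show that every positive harmonic function $v$ on $\Omega_L$ satisfies
$$\sum_{\nabla g(c)=0}v(c)\le\theta\,v(\infty).\tag{12}$$
For $\epsilon>0$, let
$$L^\epsilon=L\cup\{z\in\Omega_L:\ g(z)\le\epsilon v(z)\}.$$
This set is compact. Its complement is connected by the maximum principle and has Green function $g-\epsilon v$.

Each component of $L^\epsilon$ meets $L$. Otherwise some nonempty, relatively open and closed subset of $L^\epsilon$ would miss $L$, and $g-\epsilon v$ would have a local minimum there. Hence $L^\epsilon\in\mathcal A$, and $L^\epsilon$ has no more components than $L$. Its capacity is given by
$$\log\operatorname{cap}L^\epsilon=\log\operatorname{cap}L+\epsilon v(\infty).$$

By Rouché's theorem, for small $\epsilon$ a critical point $c$ of $g$ of multiplicity $k$ gives $k$ critical points $c'$ of $g-\epsilon v$, at distance $O(\epsilon^{1/k})$ from $c$. The component count shows that there are no others outside $L^\epsilon$. Since $g(c')-g(c)=O(\epsilon^{(k+1)/k})$,
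$$PW(L^\epsilon)=PW(L)-\epsilon\sum_cv(c)+o(\epsilon).$$
Now (12) follows from $\mathcal J(L^\epsilon)\ge\mathcal J(L)$.

**Step 3: from (12) to (11).** Both statements are conformally invariant, so we may assume that $\Omega_L$ has analytic boundary. Apply (12) to the Poisson kernel at a boundary point. This shows that the inward normal derivative of $\psi$ is at most $\theta$ times that of $g$. Both functions vanish on the boundary, so
$$|\nabla\psi|\le\theta|\nabla g|\quad\text{on }\partial\Omega_L.$$

The function $e^{-2\psi}\,|\partial\psi/\partial g|$ is locally the modulus of a holomorphic function throughout $\Omega_L$. Indeed, at a critical point of multiplicity $k$, the quotient has a pole of order $k+1$, while $e^{-2\psi}$ vanishes to order $2k\ge k+1$. At infinity the quotient is $O(1/z)$. The maximum principle bounds this function by $\theta$, that is,
$$|\nabla e^{-2\psi}|\le2\theta\,|\nabla g|.$$

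From a dense set of starting points, the curve of steepest descent of $g$ reaches the boundary without meeting a critical point. Integrating along it gives $1-e^{-2\psi}\le2\theta g$. By continuity this holds everywhere. $\blacksquare$

**Lemma 7.** *Fix $\Lambda>0$, and let $L_n$ be given by Lemma 6 with $\theta=n/\Lambda$ and $\delta=n^{-2}$. For each compact $T\subset\Omega_K$ there is a constant $C$ such that, for all large $n$,*
$$T\cap L_n=\varnothing,\qquad0\le g_K-g_{L_n}\le C/n\ \text{ on }T.$$
*Moreover, $PW(L_n)\to PW(K)$.*

*Proof.* The function $u_n=g_K-g_{L_n}$ is nonnegative and superharmonic on $\Omega_K$. By (10),
$$u_n(\infty)=\log(\operatorname{cap}L_n/\operatorname{cap}K)=O(1/n).$$
As before, the sets $L_n$ lie in a fixed disk.

Suppose that points $z_n\in L_n$ converge along a subsequence to $z\in\Omega_K$. Their components meet $K$, and so have diameters bounded below. By (9), eventually $u_n\ge g_K(z)/2$ on a fixed disk about $z$. The minimum principle then bounds $u_n(\infty)$ away from zero, a contradiction.

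So $L_n$ eventually misses each compact subset of $\Omega_K$, and Harnack's inequality gives the bound on $u_n$. Hurwitz's theorem gives $\liminf PW(L_n)\ge PW(K)$, and (10) gives $\limsup PW(L_n)\le PW(K)$. $\blacksquare$

### 4.2 A weighted Chebyshev estimate

**Lemma 8.** *Let $L$ be a finite system satisfying (11), let $g=g_L$, and let $0<a<b<1/(2\theta)$. Let $Q$ be harmonic near $\{g\le b\}$. Let $V$ be harmonic on $\mathbb C\setminus L$, with $V(z)=\log|z|+\gamma+o(1)$ at infinity. Suppose that, for some $M\ge1$,*
$$g/M\le V-Q\le Mg\quad\text{on }\{0<g\le b\}.$$
*Put $\kappa=\kappa(a/b)$ and*
$$q=e\kappa\,(1-2\theta b)^{-1/2}\,e^{n(Ma-b/M)}.$$
*If $q<1$, then some monic polynomial $P$ of degree $n$ satisfies*
$$\|Pe^{-nQ}\|_L\le\frac{(1+e)\kappa\,e^{nMa}}{1-q}\;e^{PW(L)-n\gamma}.$$

*Proof.* Let $t_n$ be the least value of the left side over monic polynomials of degree $n$. By Hahn–Banach, there is a measure $\lambda$ on $L$ that annihilates $\mathcal P_{n-1}$ and satisfies
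$$\int z^n\,d\lambda=t_n,\qquad\int e^{nQ}\,d|\lambda|=1.$$
Define
$$I(s)=\frac1{2\pi}\int_{g=s}|\widehat\lambda|\,e^{nQ}\,|d\zeta|,\qquad J(s)=\frac1{2\pi}\int_{g=s}|\widehat\lambda|\,e^{nV-\psi_L}\,|d\zeta|.$$

Since $\psi_L=+\infty$ at critical points, (11) shows that $g$ has none below the level $1/(2\theta)$. So for $b'$ slightly larger than $b$, the set $\{g<b'\}$ is a disjoint union of Jordan domains, one around each component of $L$. Each gives a collar whose level parameter is a constant multiple of $g$. The ratio of the two levels is thus $a/b$ in every collar.

On these Jordan domains choose a holomorphic function $\phi$ with $|\phi|=e^{nQ}$. The form $\phi\widehat\lambda\,d\zeta$ has source $\phi\lambda$, of total variation $1$. Summing Lemma 5 over the components gives
$$I(a)\le\kappa\,\big(eI(b)+1+e\big).\tag{13}$$

Next consider
$$S=|\widehat\lambda|\,e^{nV-\psi_L}/|\nabla g|.$$
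The zeros of $e^{-\psi_L}$ cancel those of $|\nabla g|$. So $S$ is locally the modulus of a holomorphic function on $\Omega_L$, including at infinity, where $S(\infty)=t_ne^{n\gamma-PW(L)}$.

Harmonic measure at infinity for the domain $\{g>s\}$ is $|\nabla g|\,|d\zeta|/2\pi$. Hence $J(s)$ is the mean of $S$ with respect to this measure, and subharmonicity gives
$$t_ne^{n\gamma-PW(L)}\le J(b)\le J(a).\tag{14}$$
The hypothesis on $V-Q$, together with $\psi_L\ge0$ and (11), gives
$$J(a)\le e^{nMa}I(a),\qquad J(b)\ge(1-2\theta b)^{1/2}e^{nb/M}I(b).$$
Hence $e\kappa I(b)\le qI(a)$. By (13), $I(a)\le(1+e)\kappa/(1-q)$. Substituting this in (14) finishes the proof. $\blacksquare$

### 4.3 Proof of Theorem 2(b)

Fix $\Lambda\ge20$, and take $L$ from Lemma 6 with $\theta=n/\Lambda$. Apply Lemma 8 with
$$Q=0,\quad V=g_L,\quad\gamma=-\log\operatorname{cap}L,\quad M=1,\quad a=1/n,\quad b=5/n.$$
Using $K\subset L$ and then (10), we obtain
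$$W_n(K)\le C_\Lambda\,e^{PW(L)}\Big(\frac{\operatorname{cap}L}{\operatorname{cap}K}\Big)^n\le C_\Lambda\exp\Big(PW(L)+\Lambda\big(PW(K)-PW(L)\big)+n\delta\Big),$$
where
$$C_\Lambda=\frac{4.28\,e(1+e)}{1-4.28\,e^{-3}(1-10/\Lambda)^{-1/2}}.$$

We have $C_{20}<62$. Taking $\Lambda=20$, using $PW(L)\ge0$, and letting $\delta\to0$ proves the first bound.

For the second, take $\delta=n^{-2}$. Lemma 7 gives $\limsup W_n(K)\le C_\Lambda e^{PW(K)}$. Finally, $C_\Lambda<55$ for large $\Lambda$. $\blacksquare$

### 4.4 Proof of Theorem 3

Below, $C\ge1$ denotes constants independent of $n$. Let $\mu_E,\mu_G$ be the equilibrium probability measures of the condenser. Put $U_E(z)=\int\log|z-t|\,d\mu_E(t)$, and define $U_G$ likewise. Since the sets are regular, these potentials are continuous, and for some constant $\alpha$ [13, Ch. VIII],
$$U_E-U_G=\alpha\ \text{ on }E,\qquad U_E-U_G=\alpha+\log h\ \text{ on }G.\tag{15}$$
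On $\Omega_E$, the function $U_E-U_G-\alpha$ is the Green potential of $\mu_G$. Evaluating it at infinity gives $-\alpha=\int g_E\,d\mu_G$.

Fix a domain $\Omega_0$ containing $G\cup\{\infty\}$ whose closure lies in $\Omega_E$. By Harnack's inequality, there is $M\ge1$ such that every nonnegative harmonic function $v$ on $\Omega_0$ satisfies
$$v(\infty)/M\le v\le Mv(\infty)\quad\text{on }G.\tag{16}$$
Since $\kappa(1/\beta)=O(\beta)$, we can fix $\beta>1$ with
$$\sqrt2\,e\,\kappa(1/\beta)\,e^{M-\beta/M}\le\tfrac12.$$

Let $L=L_n$ be as in Lemma 7, with $K=E$ and $\Lambda=4\beta$. Put $a=1/n$ and $b=\beta/n$, so that $2\theta b=1/2$. For large $n$, Lemma 7 shows that $\{g_L\le b\}$ misses $\overline{\Omega_0}$. Set
$$Q=U_G,\qquad V(z)=\int\big(\log|z-t|+g_L(z,t)\big)\,d\mu_G(t).$$
The logarithmic singularities cancel, so $V$ is harmonic on $\mathbb C\setminus L$. By Lemma 7, its constant at infinity satisfies
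$$\gamma=\int g_L\,d\mu_G\ge-\alpha-C/n.$$
Applying (16) to $v=g_L(z,\cdot)$ verifies the hypothesis on $V-Q$ in Lemma 8, and $q\le1/2$ by the choice of $\beta$. That lemma and (15) give a monic polynomial $P$ of degree $n$ with
$$|P|\le Ce^{nU_E}\quad\text{on }E.\tag{17}$$

We also need a lower bound on $G$. The function $\log|P|-nU_E$ is subharmonic on $\Omega_E$, is at most $\log C$ there, and vanishes at infinity. By the Poisson–Jensen formula,
$$\sum_{P(x)=0}g_E(x)\le\log C.$$
So the number of zeros of $P$ in $\Omega_0$ is bounded independently of $n$. Move each of them to a fixed point of $E$. Each move multiplies $|P|$ on $E$ by at most $\operatorname{diam}E/\operatorname{dist}(E,\Omega_0)$. Thus (17) still holds with a larger $C$, and $P$ is still monic.

Now $\log C+nU_E-\log|P|$ is nonnegative and harmonic on $\Omega_0$, with value $\log C$ at infinity. By (16),
$$|P|\ge C^{1-M}e^{nU_E}\quad\text{on }G.$$

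Interchanging the sets gives $\widetilde P\in\mathcal P_n$ with $|\widetilde P|\le Ce^{nU_G}$ on $G$ and $|\widetilde P|\ge C^{-1}e^{nU_G}$ on $E$. By (15), the quotient $r=P/\widetilde P$ satisfies $|r|\le Ce^{n\alpha}$ on $E$ and $|r|\ge C^{-1}e^{n\alpha}h^n$ on $G$. This proves the theorem for large $n$. The remaining values follow from $Z_n\le1$. $\blacksquare$

## 5. Proof of Theorem 4

**(a)** The singular value bound follows from Theorem 1 and the inequality $\sigma_{k\rho+1}(X)\le Z_k(E,G)\|X\|$ [3, Theorem 2.1].

The ADI error after $k$ steps is $r(A)Xr(B)^{-1}$. For the upper bound on the number of steps, use the function $r$ from Section 3.2. Since $135^2<e^{10}$, we may perturb it so that its numerator and denominator have degree exactly $k$. For the lower bound, the scalar equations with $A=z\in E$ and $B=\zeta\in G$ have relative error $|r(z)/r(\zeta)|$. By (1), the supremum of these errors is at least $h^{-k}$.

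**(b)** We use the splitting of Townsend and Wilber [15]. Write $X=X_1+\dots+X_k+X'$, where $X_i$ solves the equation for the $i$th term of the singular value decomposition of $F$, and $X'$ solves it for the remainder.

For normal $A$ and $B$ whose spectra are at distance at least $d$, every $Y$ satisfies $\|Y\|\le3\|AY-YB\|/d$. This is the theorem of Bhatia, Davis and McIntosh, with the constant estimated by Bhatia, Davis and Koosis; see [4, §VII.2]. With $d=\operatorname{dist}(E,G)$, it gives $\|X_i\|\le3\sigma_i(F)/d$ and $\|X'\|\le3\sigma_{k+1}(F)/d$. Use (a) to approximate each $X_i$ with rank at most $s_i$, discard $X'$, and add the errors.

**(c)** Let $\Psi$ map $\mathbb A=\{1<|w|<h\}$ conformally onto the ring domain between $E$ and $G$, with the unit circle corresponding to $E$. It is bounded near $\partial\mathbb A$. Its radial limits exist almost everywhere, and lie in $E$ on the inner circle and in $G$ on the outer one.

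Fix $z_G\in G$ and put $\Theta=1/(\Psi-z_G)$. This function is holomorphic and univalent on $\mathbb A$. The kernel
$$N(w,v)=\frac1{\Theta(v)-\Theta(w)}=\frac{(\Psi(w)-z_G)(\Psi(v)-z_G)}{\Psi(w)-\Psi(v)}\tag{18}$$
is bounded near $\{|w|=1\}\times\{|v|=h\}$. Its boundary values define a compact operator $\mathcal X:L^2(|v|=h)\to L^2(|w|=1)$, with normalized arc length on each circle.

The map $\Theta$ sends concentric circles to positively oriented Jordan curves, so $\Theta'$ has winding number zero. Splitting the Laurent series of $\log\Theta'$ gives $\Theta'=a_+a_-$, where $a_+$ is holomorphic on $|w|<h$ and $a_-$ is holomorphic on $|w|>1$. Then
$$a_+(w)N(w,v)a_-(v)-\frac1{v-w}=\sum_{j,l\in\mathbb Z}R_{jl}\,w^jv^{-l-1}$$
is holomorphic on $\mathbb A\times\mathbb A$, because the poles on the diagonal cancel. By Parseval's identity on $|w|=|v|=\sqrt h$, the numbers $S_{jl}=R_{jl}h^{(j-l)/2}$ are square summable. Fix $j_0\ge0$ with
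$$\sum_{j,l\ge j_0}|S_{jl}|^2\le\tfrac14.$$

Compress the operator $a_+\mathcal Xa_-$ to the orthonormal functions $w^j$ and $(v/h)^{l+1}$ with $j_0\le j,l\le j_0+k$. By bounded convergence, the resulting matrix has entries
$$(\delta_{jl}+R_{jl})\,h^{-l-1}=h^{-1}\,h^{-j/2}(\delta_{jl}+S_{jl})\,h^{-l/2}.$$
Its smallest singular value is at least $\frac12h^{-1-j_0-k}$. The multipliers $a_+$ and $a_-$ are bounded on the circles where they act. Hence $\sigma_{k+1}(\mathcal X)\ge2c\,h^{-k}\|\mathcal X\|$ for all $k$, with $c=c(E,G)>0$.

Finally, fix $k$ and approximate the two boundary functions of $\Psi$ uniformly by simple functions. Let these take values $z_p\in E$ and $\zeta_q\in G$ on sets of measures $m_p$ and $m'_q$. By (18), the corresponding operators converge to $\mathcal X$ in norm. Their nonzero singular values are those of the matrices
$$X_{pq}=\frac{\sqrt{m_p}\,(z_p-z_G)\,(\zeta_q-z_G)\sqrt{m'_q}}{z_p-\zeta_q}.$$
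For a sufficiently close approximation, $X\ne0$ and $\sigma_{k+1}(X)\ge c\,h^{-k}\|X\|$. The matrix $\operatorname{diag}(z_p)X-X\operatorname{diag}(\zeta_q)$ has rank one. $\blacksquare$
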